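\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\rl}{{\mathbb{R}}}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{{\mathrm{dist}}}
\newcommand{\lst}{\lambda_{\rm st}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{Rational approximation and singular Lagrangian embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every compact smooth real manifold of dimension $n$ carries $n$ smooth complex-valued
functions whose rational combinations are uniformly dense in the continuous functions, and $n+1$ smooth
functions whose polynomial combinations are dense. For a closed manifold neither number can be lowered.
In particular, $S^2$ and $\mathbb RP_2$ have rationally convex topological embeddings into $\mathbb C^2$
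with smooth components.
\end{abstract}

\maketitle

\section{Introduction}

We ask how many smooth functions on a compact real manifold are needed to approximate all continuous
functions by algebraic operations. The torus $(S^1)^n$ shows what to expect. By Fej\'er's theorem, rational
combinations of $e^{i\theta_1},\dots,e^{i\theta_n}$ are dense in the space of continuous functions, and
polynomial combinations become dense once $e^{-i(\theta_1+\dots+\theta_n)}$ is added to the list. We prove
that the same numbers work for every manifold.

\begin{theorem}\label{t.main}
Let $M$ be a compact smooth manifold of dimension $n\ge1$, possibly with boundary. There exist
$C^\infty$-smooth functions $f_1,\dots,f_{n+1}:M\to\cx$ with the following properties.
\begin{itemize}
\item[(i)] Every $F\in C^0(M)$ is a uniform limit of functions $R_k(f_1,\dots,f_n)$, where the $R_k$ are
rational functions on $\cx^n$ whose denominators have no zeros on the image of $f=(f_1,\dots,f_n)$. In
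particular, $f$ is injective and $f(M)$ is rationally convex.
\item[(ii)] Every $F\in C^0(M)$ is a uniform limit of holomorphic polynomials in $f_1,\dots,f_{n+1}$.
\end{itemize}
If $M$ has no boundary, then neither {\rm(i)} nor {\rm(ii)} can hold with fewer functions, even continuous ones.
\end{theorem}

Here a compact set $X\subset\cx^n$ is {\it rationally convex} if its complement is a union of complex
algebraic hypersurfaces. We write $R(X)$ for the uniform closure on $X$ of the rational functions with poles
off $X$. The equality $R(X)=C^0(X)$ implies rational convexity. The lower bounds in the theorem are
classical, see \cite[Cor.~2.3.5 and 2.3.10]{St}.

Shafikov and Sukhov \cite{SS} proved (i) for all closed surfaces other than $S^2$ and $\rl P_2$. On these
two they approximate $F$ only after composing it with a diffeomorphism that depends on $F$. Gupta and
Shafikov \cite{GS1} asked whether $\cx^2$ contains a rationally convex topological sphere, and left open
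the optimal numbers in (i) and (ii) in higher dimensions. Theorem~\ref{t.main} answers these questions. The
preprint \cite{BS} asserts (i) for all surfaces with merely continuous $f_1,f_2$, and records the smooth case
as open. We do not use it, and we were unable to verify it: the surfaces built there contain contractible
curves that bound discs in complex lines.

Statement (ii) with continuous functions is due to Vodovoz and Zaidenberg \cite{VZ}. With smooth functions
it was proved for $n\le 11$ by Arosio, Samuelsson Kalm and Wold \cite{ASW}. For general $n$ the best bound
known to us, for rational as well as polynomial approximation, was about $5n/4$, see \cite{GS2}. The papers
\cite{ASW,GS2} produce smooth embeddings. Our maps are smooth and injective but are not immersions, so we
make no claim about polynomially convex smooth embeddings.

The link between rational convexity and Lagrangian geometry comes from Duval and Sibony \cite{DS} and
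Gayet \cite{Ga}, and, as in \cite{SS}, our functions are the components of a singular Lagrangian map. For
$n\ge3$ we construct this map in Section~3. It is piecewise linear near the codimension one skeleton of a
triangulation, and the top cells are filled in by the theorem of Eliashberg and Murphy \cite{EM}. That theorem
fails for $n=2$, where a Lagrangian sphere with one conical point would violate the slice Bennequin
inequality \cite[\S1]{EM}. In Section~2 we therefore allow several sheets to meet at a conical point, and show
that such a point can be replaced by disjoint sheets, each with a conical point of the same kind. The required
map is the limit of infinitely many replacements. This rests on Freedman's reimbedding theorem for Casson
towers \cite{Fr}, which Gompf \cite{Go} used to give topological surfaces Stein neighbourhoods. Section~4
contains a direct approximation theorem for singular Lagrangian sets, and Theorem~\ref{t.main} is proved in
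Section~5.

\section{Singular Lagrangian surfaces}

We use the forms $\om=\sum dx_j\wedge dy_j$ and $\lst=\frac12\sum(x_jdy_j-y_jdx_j)$ on $\cx^n$. If
$\Lambda$ is a closed Legendrian submanifold of the unit sphere, possibly disconnected, then the cone
$\{t\zeta:t\ge0,\ \zeta\in\Lambda\}$ is Lagrangian away from the origin. A point $o$ of a set $X$ is
{\it conical with link $\Lambda$} if $X$ coincides with this cone in a Darboux chart centred at $o$.

In this section $n=2$, and immersed surfaces have only finitely many transverse double points. To
{\it add a kink} is to insert a double point, of either sign, by Whitney's local model. A {\it kinky handle} is a
regular neighbourhood of an immersed disc, whose boundary is the {\it attaching circle}. We allow the disc to
be embedded, which gives an ordinary 2-handle. The boundary of a kinky handle contains a {\it standard family}
of framed circles, one for each double point. Attaching 2-handles along them produces an ordinary 2-handle,
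and this determines a framing of the attaching circle. A {\it Casson tower} of height one is a kinky handle.
A tower of height $h+1$ is obtained from one of height $h$ by attaching kinky handles, which form the stage
$h+1$, along the standard families of the stage $h$. We need the following facts about smooth towers, see
\cite{Fr,GoS}.

\begin{itemize}
\item[(T1)] A tower is diffeomorphic to $\natural^m(S^1\times B^3)$ for some $m\ge0$. The inclusion of the
first six stages into a tower of height seven is trivial on $\pi_1$.
\item[(T2)] If kinks are added to the disc of a handle of stage $j$, the handle splits into a kinky handle
about the new disc and 2-handles attached along the new circles of its standard family. Counting these
2-handles in the stage $j+1$, or discarding them if $j$ is the top stage, we get a tower of the same height
inside the old one, with the same attaching circle.
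\item[(T3)] (Freedman's reimbedding theorem \cite[\S4]{Fr}, see also \cite{GoS,Bi}.) Every tower of height
six contains a tower of height seven with the same attaching circle.
\end{itemize}
The usual definition requires a double point in every handle. By (T2), each of our towers contains a tower of
this kind.

We call a Legendrian link in $S^3$ {\it admissible} if its components are the attaching circles of disjoint
towers of height six in the unit ball. For a connected surface $\Sigma$, a {\it pinched copy} of $\Sigma$ is a
closed set $P\cup\{o\}\subset\cx^2$, where $P$ is an embedded Lagrangian surface diffeomorphic to $\Sigma$
minus finitely many (at least one) disjoint closed discs, and $o$ is a conical point with admissible link.
The ends of $P$ at the removed discs are required to be the cones over the components of this link.

\begin{prop}\label{p.surf}
{\rm(i)} Every closed connected surface has a pinched copy in $\cx^2$.

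{\rm(ii)} If $\Lambda_1\cup\dots\cup\Lambda_k$ is an admissible link, then there are disjoint pinched copies
$Y_1,\dots,Y_k$ of $\rl^2$ such that $Y_i$ coincides outside a compact set with the cone over $\Lambda_i$.
\end{prop}

The proof uses four lemmas. A {\it Liouville domain} is a smoothly bounded compact domain $W\subset\cx^2$
with a primitive $\lambda$ of $\om$ near $W$ whose Liouville field $Z$, defined by $i(Z)\om=\lambda$, points
outwards. It is {\it exact} if $\lst-\lambda$ is exact on $W$. Its {\it skeleton} is the intersection of the
images of $W$ under the backward flow of $Z$. The flow identifies the complement of the skeleton in $W$ with
$(-\infty,0]\times\partial W$, where $\lambda=e^t(\lambda|_{\partial W})$.

We consider properly immersed surfaces in $\cx^2\setminus\inte W$ that meet $\partial W$ transversely along
their boundary, and that are compact or coincide with a Lagrangian cone outside a compact set. A Lagrangian
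surface $L$ of this kind is {\it attached} to $W$ if it is embedded and tangent to $Z$ near $\partial W$.
Then $\partial L$ is Legendrian. To {\it shrink} $W$ means to replace it by its image under the backward flow,
and to prolong $L$ along the flow lines. This is the result of an ambient isotopy supported near $W$. A
connected $L$ is {\it exact} if $\lst|_L=dg$ on the abstract surface. The {\it action} of a double point is
then the difference of the values of $g$ at its two preimages.

\begin{lemma}\label{l.thick}
Let $L$ be attached to $W$. Let $A\subset L$ be a compact subsurface that contains a collar of $\partial L$
and, for each double point, contains either both preimages in its interior or neither. Then the union $W'$ of
$W$ and an arbitrarily thin normal disc bundle of $A$, with corners rounded, is a Liouville domain whose form
$\lambda'$ extends $\lambda|_W$ and vanishes on $L$ near $A$. In particular, $L\setminus\inte W'$ is attached
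to $W'$.

If $A$ has no double points, the Liouville field on $A$ can be taken to be a positive multiple of any field
$v_0$ that equals $Z$ near $\partial L$ and points outwards along $\partial A\setminus\partial L$.
\end{lemma}

\begin{proof}
In a suitable Darboux chart the sheets at a double point are $\rl^2$ and $i\rl^2$. Adding to $W$ small round
balls with the radial Liouville field, we may assume that $A$ is embedded. Near $\partial L$ the contact form
of $\partial W$ is $y\,d\theta-dz$ with $\partial L=\{y=z=0\}$. In the coordinates $q=(\theta,t)$,
$p=(e^ty,e^tz)$ we get $\lambda=p\,dq-d\langle p,\partial_t\rangle$. Extend these coordinates to an
identification of a neighbourhood of $A$ with a neighbourhood of the zero section in $T^*L$. Choose a metric
on $L$ that is a product on a collar where $v_0=\partial_t$.

Let $v=\chi v_0$, where $\chi$ equals $1$ near $\partial L$, decreases with $t$ across this collar to a small
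positive constant, and is constant elsewhere. Then $\langle\nabla_\xi v,\xi\rangle\le\frac12|\xi|^2$ on $A$.
The form $\lambda'=p\,dq-d\langle p,v\rangle$ extends $\lambda$ and vanishes on $L$. Its Liouville field $Z'$
projects to $v$ and satisfies $Z'|p|^2\ge|p|^2$. Hence $Z'$ points outwards along every face of
$W\cup\{q\in A,\ |p|\le\e\}$, and the corners can be rounded transversely to $Z'$.
\end{proof}

We call $W'$ the {\it thickening} of $W\cup A$. It retracts onto $W\cup A$. So $W'$ is exact if $W$ is exact
and the components of $A$ are disjoint, exact, meet $W$ in one circle each, and have double points of action
zero only.

The next lemma achieves the last condition. It uses the positive loop of a stabilized Legendrian knot found by
Colin, Ferrand and Pushkar \cite{CFP}. Actions of double points are adjusted by other means in \cite{EM}, and
exact singular Lagrangian surfaces in $\cx^2$ appear in \cite{Li,DL}.

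\begin{lemma}\label{l.action}
Let $L$ be attached to $W$, and let $F$ be an exact component of $L$, disjoint from the others. Suppose that
$\partial F$ is a knot that has been stabilized in a ball $Q\subset\partial W$ missing the rest of
$\partial L$. After shrinking $W$, one can isotope $F$ to an exact Lagrangian surface all of whose double
points have action zero. The isotopy has compact support in any given neighbourhood of $W\cup F$, away from
$W$ and from the other components.
\end{lemma}

\begin{proof}
It suffices to change the action of one double point by a given amount, keeping the other actions. Let
$a\in F$ be one of its preimages. Let $A$ be a collar of $\partial L$ together with a band in $F$. Place the
feet of the band on the two sides of the arc $Q\cap\partial F$, so that a component $\sigma$ of $\partial A$
passes over this arc and bounds a disc $D\subset F$ containing $a$ and no other preimage of a double point.
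Let $W'$ be the thickening of $W\cup A$, with $v_0=Z$ on the collar. The Liouville flow embeds $Q$ into
$\partial W'$, preserving the contact structure, and carries the stabilized arc into $\sigma$. Thus $\sigma$
is a stabilized knot in the complement of the other components of $L\cap\partial W'$.

Consider in $S^1\times\rl^2$, with the contact form $y\,d\theta-dz$, the Legendrian knots
\begin{equation}\label{e.zig}
\theta=s+3\sin s,\qquad y=\pm\eta\,(3-2\cos s),\qquad z=\pm\eta\,(7-3\cos s)\sin s ,
\end{equation}
where $\eta>0$ is small. Their projections to the $(\theta,y)$-cylinder have exactly one loop, so they are the
two stabilizations of $\{y=z=0\}$. A stabilization is determined up to Legendrian isotopy by its sign. Hence
$\sigma$ has a neighbourhood $V=\{|y|,|z|<r\}$ in $\partial W'$, disjoint from the other components, in which
it is given by \eqref{e.zig}. For some $t_0$ the flow embeds $(-\infty,t_0)\times V$ into $W'$, with
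$\lambda'=e^t(y\,d\theta-dz)$. The surface $L$, prolonged into $W$ along the flow, meets this set exactly in
$(-\infty,t_0)\times\sigma$.

Put $\mu=e^ty$, and let $k$ be a smooth function with compact support in $\{0<|\mu|<\eta e^{t_0}\}$. The map
$$
\Phi(t,\theta,y,z)=(t,\theta+k(\mu),y,z)
$$
satisfies $\Phi^*\lambda'=\lambda'+\mu\,dk(\mu)$, so it is symplectic. Since $\eta\le|y|\le5\eta$ on
$\sigma$, it moves only a compact subannulus of $(-\infty,t_0)\times\sigma$. The same holds for the isotopy
given by $\tau k$, $0\le\tau\le1$. The trace of this isotopy is compact and misses the skeleton of $W'$, which
contains the skeleton of $W$. It therefore misses $W$ after sufficient shrinking.

Replace the annulus by its image under $\Phi$. The integral of $\lambda'$ along a path crossing it changes by
$\int\mu\,dk=-\int k\,d\mu$, taken over the half-line of values of $\mu$, and this number is arbitrary. The
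integral of $\lst$ changes by the same amount, because $\lst-\lambda'$ is closed. So the primitive of $\lst$
changes by a prescribed constant on $D$, and is unchanged on the other side of the annulus. The knot
$\partial F$ is still stabilized.
\end{proof}

\begin{lemma}\label{l.lag}
Let $W$ be exact, let $L$ be a Lagrangian attached to $W$, possibly empty, and let $F$ be a connected
immersed surface, disjoint from $L$, whose boundary is a knot in $\partial W$. After adding kinks to $F$, there
is an ambient isotopy, compactly supported in any given neighbourhood of $W\cup F$, that shrinks $W$
(prolonging $L$) and takes $F$ to an attached exact Lagrangian surface whose double points have action zero.
\end{lemma}

\begin{proof}
{\it Step 1: reduction to a disc.} Isotope $\partial F$ to a Legendrian knot, and make $F$ tangent to $Z$ near
it. Near each double point isotope the sheets to Lagrangian planes. Now $F$ is Lagrangian on a collar, on discs
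about the preimages of double points, and on its end, if it has one. Fix primitives of $\lst$ on these pieces.
On the collar one exists because $W$ is exact.

Cut the rest of $F$ to a disc along disjoint arcs. Coiling an arc in a small symplectic plane transverse to it
changes the integral of $\lst$ by any amount, so we can arrange that the primitives extend along the arcs. The
direction of $F$ normal to an arc can be turned, relative to the endpoints, into the symplectic orthogonal
complement of the arc. A thin band about each arc can therefore be made Lagrangian. Now $F$ is exact
Lagrangian near the closure of $F\setminus D$, where $D$ is a closed disc without double points. In
particular $\int_D\om=0$.

\smallskip
\noindent{\it Step 2: a Lagrangian immersion.} Along $\partial D$ the differential of the inclusion is a loop
of Lagrangian frames, which defines a class in $\pi_1(U(2))=\mathbb Z$. Stabilizing $\partial F$ away from the
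bands, and changing the collar accordingly, is a smooth isotopy that changes this class by $+1$ or $-1$, as we
choose. So we may assume that the class vanishes and that $\partial F$ has been stabilized at least once.

Let $O\cong\rl^2\times\rl^2$ be a thin tubular neighbourhood of an open disc slightly larger than $D$, so that
$F\cap O=\rl^2\times\{0\}$. The formal obstruction and the area of $D$ both vanish. By the relative
Gromov--Lees theorem \cite[Ch.~16]{EMi}, we can replace $D$ by a Lagrangian disc immersed in $O$ that agrees
with $D$ near the boundary. After a small Hamiltonian perturbation we get an exact Lagrangian surface $F_1$
with transverse double points.

\smallskip
\noindent{\it Step 3: the isotopy class.} We recall some standard facts, see \cite[Ch.~1]{FQ} and
\cite[\S2]{JKRS}. By the Smale--Hirsch theorem, $F_1\cap O$ is regularly homotopic with compact support in $O$
to the flat plane with kinks. A generic regular homotopy can be arranged as finger moves followed by Whitney
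moves. So suitable finger moves turn $F_1\cap O$ into a surface that is also obtained by finger moves from a
flat plane with kinks. The result of a finger move depends only on the homotopy class of its guiding arc. The
complement of a flat plane with kinks has fundamental group $\mathbb Z$, generated by a meridian, so there is
only one such class, and a finger move just adds two kinks of opposite signs. Thus finitely many finger moves
in $O$ turn $F_1$ into a surface isotopic to $F$ with kinks.

These moves can be made through exact Lagrangian immersions. By the isotropic neighbourhood theorem there are
Darboux coordinates near a guiding arc in which it is $\{x=0,\ y_2=0,\ 0\le y_1\le1\}$ and the sheets at its
ends are $\{y=0\}$ and $\{y=(1,0)\}$. Let $\chi(x_2)\ge0$ be a bump function with small support, whose only
critical point in $\{\chi>0\}$ is the nondegenerate maximum $\chi(0)=1$. Let $\phi(x_1)\ge0$ have small
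support, with $\phi$ and the negative part of $\phi'$ very small, and with $\phi'$ having a single
nondegenerate peak at $0$ of height slightly above $1$. The graphs $y=\tau\,d(\phi\chi)$, $0\le\tau\le1$, stay
close to the arc. They meet the second sheet exactly where $x_2=0$ and $\tau\phi'(x_1)=1$. This family is a
finger move along the arc.

The boundary knot is still stabilized, and Lemma~\ref{l.action} completes the proof.
\end{proof}

\begin{lemma}\label{l.ball}
Let $U\subset\cx^2$ be open and connected. Let $H\subset U$ be an exact Liouville domain diffeomorphic to
$\natural^m(S^1\times B^3)$ with $\pi_1(H)\to\pi_1(U)$ trivial, and let $L\subset U$ be an embedded Lagrangian
attached to $H$. After shrinking $H$, there is a Liouville domain $B$ diffeomorphic to the ball, with
$H\subset B\subset U$, such that $L\setminus\inte B$ is attached to $B$ and $L\cap B$ consists of a collar of
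$\partial L$ and finitely many discs.
\end{lemma}

\begin{proof}
{\it Step 1: a standard model.} Assume $m\ge1$. Join $m$ copies of $(T^*S^1,p\,d\theta)$ in a chain by
Weinstein 1-handles, and multiply the resulting Liouville surface by $(\cx_w,\lst)$. The skeleton $\Gamma$ of
the product lies in $\{w=0\}$, and consists of $m$ circles $c_i$ and arcs joining them. Near $c_i$ the
Liouville field is $p\,\partial_p$ plus one half of the radial field in $w$.

The contact structure of $\partial H$ is fillable, hence tight, and $\#^m(S^1\times S^2)$ carries only one
tight contact structure up to contactomorphism, see \cite[Ch.~4]{Ge}, \cite[Ch.~16]{CE}. So there is a
Liouville domain $H_0\supset\Gamma$ in the model such that the complements of the skeleta in $H$ and $H_0$ are
isomorphic, together with their Liouville forms. Replace $H$ by $H_0$ in $U$, and call the resulting
symplectic manifold $U_0$. Since $H$ is exact, $U_0$ has a primitive $\lambda_0$ that equals the model form on
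$H_0$. In particular $\int_{c_i}\lambda_0=0$. As $H$ is a regular neighbourhood of a graph, removing it does
not change $\pi_1(U)$. Hence loops in $\partial H$ contract in $U\setminus\inte H$, and the $c_i$ are
contractible in $U_0$.

\smallskip
\noindent{\it Step 2: Lagrangian discs.} Choose $m$ small disjoint Lagrangian discs in $U_0$. In dimension four
homotopic links are isotopic, so there is a smooth isotopy $c_i^t$ from their boundaries to the $c_i$,
stationary near $t=0,1$. We make $\int_{c_i^t}\lambda_0$ vanish for all $t$. Take a family of Darboux charts in
which a piece of $c_i^t$ is the segment $z_1=s\in\rl$, $z_2=0$, and replace this piece by
$$
z_1=s,\qquad z_2=\e\,\beta(t)\chi(s)\bigl(\cos Ns+i\,b(t)\sin Ns\bigr).
$$
Here $\chi$ is a bump function, and $\beta$ vanishes at $t=0,1$ and equals $1$ on the support of the error. The
integral changes by $\frac12\e^2\beta^2 bN\int\chi^2ds$. For small $\e$ and large $N$, a smooth $b$ with
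$|b|\le1$ cancels the error.

Now the 1-form $i(\dot c_i^t)\om$ has zero integral over $c_i^t$. It therefore agrees, at the points of
$c_i^t$, with the differential of a function supported near $c_i^t$. So the isotopy extends to a compactly
supported Hamiltonian isotopy of $U_0$. It takes the small discs to disjoint embedded Lagrangian discs
$\Delta_i$ with $\partial\Delta_i=c_i$.

\smallskip
\noindent{\it Step 3: collars.} Near $c_i$ parametrize $\Delta_i$ as $(\theta,p(\theta,r),w(\theta,r))$ with
$r\ge0$ and $p=w=0$ for $r=0$. Since $\Delta_i$ is Lagrangian, $p=O(r^2)$, and so $\partial_rw\ne0$. The maps
$$
(\theta,r)\mapsto\bigl(\theta,\ s^{-2}p(\theta,sr),\ s^{-1}w(\theta,sr)\bigr),\qquad 0\le s\le1,
$$
form a smooth family of Lagrangian collars fixed on $c_i$. This isotopy is Hamiltonian, and we can cut off its
Hamiltonian outside a small neighbourhood of $c_i$. Thus we may assume that near $c_i$ the disc $\Delta_i$ has
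the form $(\theta,r^2\kappa(\theta),r\,e(\theta))$ with $e\neq0$. This collar is invariant under the Liouville
flow and meets $\Gamma$ only in $c_i$. After a generic Hamiltonian perturbation, the whole interior of
$\Delta_i$ misses $\Gamma$.

\smallskip
\noindent{\it Step 4: cancellation.} The complements of the skeleta in $U$ and $U_0$ are the same. After
shrinking $H$ we therefore get disjoint Lagrangian discs in $U$ attached to $H$. Their boundaries are
geometrically dual to the $m$ spheres cut on $\partial H_0$ by fibres $\{\theta=\mathrm{const}\}$ of the $m$
cylinders, and these spheres bound 3-balls that cut $H_0$ into a 4-ball. By the Laudenbach--Po\'enaru theorem
\cite{LP}, the identification $\partial H=\partial H_0$ extends to a diffeomorphism $H\to H_0$. Hence $H$ with
2-handles attached along these discs is a ball.

Perturb the discs, keeping them Lagrangian and attached, so that their boundaries miss $\partial L$ and they
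are transverse to $L$. Apply Lemma~\ref{l.thick} to their union with $L$. Take for $A$ the discs, a collar of
$\partial L$, and small discs in $L$ about the intersection points. The thickening is the required $B$.
\end{proof}

We also use the following theorem of Gromov and McDuff, see \cite[Thm~9.4.2]{MS}.

\medskip
\noindent{\it A connected exact symplectic 4-manifold that coincides outside a compact set with the complement
of a ball in $\cx^2$ is symplectomorphic to $\cx^2$, by a map that is the identity outside a compact set.}
\medskip

\begin{proof}[Proof of Proposition~\ref{p.surf}]
{\it Step 1: the smooth data.} In case (i), let $\Sigma$ be a smooth embedded copy of the surface in
$U=\cx^2$. Let $T$ be a tubular neighbourhood of a disc in $\Sigma$, viewed as a tower of height six with empty
upper stages.

In case (ii), the unions of the given towers with the parts of the cones outside the unit ball have disjoint
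connected neighbourhoods $U_i$. We work in each $U=U_i$ separately. Let $T$ consist of the first six stages of
the tower given by (T3). Let $\Sigma$ be its first stage disc, made radial near the boundary and continued by
the cone over $\Lambda_i$.

In both cases $\Sigma\cap T$ is the first stage disc, it contains all double points of $\Sigma$, and
$\pi_1(T)\to\pi_1(U)$ is trivial. These properties survive compactly supported isotopies of $U$. They also
survive the operation (T2), if kinks added to $\Sigma$ are first slid along $\Sigma$ into $T$.

\smallskip
\noindent{\it Step 2: a Liouville tower.} Let $T_j$ be the union of the first $j$ stages. We arrange, by
induction on $j$, that $T_j$ is an exact Liouville domain and $L=\Sigma\setminus\inte T_j$ is an embedded
Lagrangian attached to it.

Let $W$ be a small round ball centred at a regular point of the first stage disc. Apply Lemma~\ref{l.lag} to
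$F=\Sigma\setminus\inte W$, and let $A$ be the part of the first stage disc in $F$. The thickening of $W\cup A$
is exact and is a regular neighbourhood of this disc. By uniqueness of regular neighbourhoods we may take it
for $T_1$.

Given $T_j$, apply Lemma~\ref{l.lag} to the discs of the stage $j+1$ one at a time. At each application
include the discs already treated in the fixed Lagrangian, use (T2) for the added kinks, and carry the rest of
the tower along by the ambient isotopy. Then take for $T_{j+1}$ the thickening of the union of $T_j$, these
discs, and a collar of $\partial L$. It is exact because all double points have action zero.

\smallskip
\noindent{\it Step 3: the conical point.} By (T1), Lemma~\ref{l.ball} applies to $H=T_6$ and gives a ball $B$.
The surface $L\setminus\inte B$ is diffeomorphic to the original surface with finitely many discs removed. One
component of its boundary is joined by the collar to the attaching circle of $T_6$. The others bound disjoint
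embedded discs that miss $T_6$ and the collar. So the components bound disjoint towers of height six in $B$.
By Eliashberg's theorem $\partial B$ is contactomorphic to the standard sphere, and by Cerf's theorem the
contactomorphism extends to a diffeomorphism of balls, see \cite[Ch.~4]{Ge}. Thus $L\cap\partial B$ is
identified with an admissible link.

The contactomorphism also identifies the complement of the skeleton in $B$ with a punctured star-shaped domain
in $(\cx^2,\lst)$. Replace $B$ by the unpunctured domain and prolong $L$ by the cone. In case (ii) do this for
all $i$ at once. The new ambient manifold is exact, since the balls are simply connected, and it is standard at
infinity. The theorem of Gromov and McDuff identifies it with $\cx^2$, and the images of our surfaces are the
required pinched copies.
\end{proof}

\section{Singular Lagrangian embeddings in higher dimensions}

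We call a compact set $X\subset\cx^n$ a {\it singular Lagrangian set} if it is a Lagrangian submanifold outside
the disjoint union of finitely many conical points and a set $\ell(K^{n-1})$ of the following kind. Here $K$ is
a finite $n$-dimensional simplicial complex, possibly empty, with skeleta $K^j$. The map $\ell:K\to\cx^n$ sends
each simplex affinely onto an isotropic simplex of the same dimension. It is injective on a neighbourhood of
$K^{n-1}$, and the image of this neighbourhood coincides with $X$ near $\ell(K^{n-1})$.

\begin{prop}\label{p.high}
Every closed connected manifold $M$ of dimension $n\ge3$ admits a smooth injective map into $\cx^n$ whose image
is a singular Lagrangian set.
\end{prop}

Eliashberg and Murphy \cite{EM} embed $M$ with a single conical point when $TM\otimes\cx$ is trivial off a
point. The polyhedral singularities remove this hypothesis. Fix a smooth triangulation $K$ of $M$ that is a
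barycentric subdivision and whose closed stars lie in coordinate charts. Identify $K$ with $M$ as a space, and
let $b_v$ be the barycentric coordinate of the vertex $v$.

\begin{lemma}\label{l.beta}
There is a homeomorphism $\beta:M\to K$ that maps each open simplex diffeomorphically onto itself and has all
$b_v\circ\beta$ smooth on $M$.
\end{lemma}

\begin{proof}
The function $b_v$ is Lipschitz and comparable to the distance from $\{b_v=0\}$. In a chart, take a Whitney
decomposition of $\{b_v>0\}$ into cubes $Q$ of side $l_Q$, with its partition of unity $\chi_Q$. Put
$\tilde b_v=\sum\chi_Q\cdot(b_v*\eta_{\e l_Q})$, where $\eta_r$ is a mollifier of radius $r$. Then
$$
|\tilde b_v-b_v|\le C\e b_v,\qquad |D^k\tilde b_v|\le C_{k,\e}\,b_v^{1-k}.
$$
Moreover, $d\tilde b_v(x)$ lies within $C\e$ of an average of values of $db_v$ at points within $C\e b_v(x)$
of $x$. The function $e_v=\exp(-1/\tilde b_v)$, extended by zero, is smooth on $M$. Define $\beta$ by
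$b_v\circ\beta=e_v/\sum_ue_u$. It maps each open simplex properly into itself. Since a proper local
diffeomorphism of an open simplex is a diffeomorphism, it suffices to show that $\beta$ is an immersion on each
open simplex when $\e$ is small.

Suppose not. Then there are $\e_k\to0$, a simplex $\sigma$, points $x_k\in\inte\sigma$, unit vectors $\xi_k$
tangent to $\sigma$ and numbers $c_k$ such that $d\tilde b_v(\xi_k)=c_k\tilde b_v(x_k)^2$ for all vertices $v$
of $\sigma$. The $c_k$ are bounded. Pass to a subsequence along which $x_k\to x$, $\xi_k\to\xi$, $c_k\to c$,
$d\tilde b_v(x_k)\to\alpha_v$, and $b_{v_0}(x_k)\ge\dots\ge b_{v_m}(x_k)$ for a fixed ordering of the vertices
of $\sigma$. Then $\alpha_v(\xi)=c\,b_v(x)^2$. Let $\sigma_j=[v_0,\dots,v_j]$, and let $x\in\inte\sigma_s$.

For large $k$, the ball over which $db_{v_j}$ is averaged meets only those top simplices that contain
$\sigma_{\max(j,s)}$, since the coordinates of its vertices are positive there. Therefore
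$\alpha_{v_j}=db_{v_j}$ on $T_x\sigma_{\max(j,s)}$. Taking $j=m,\dots,s+1$ in turn, we get
$db_{v_j}(\xi)=0$ and $\xi\in T_x\sigma_{j-1}$. For $j\le s$ we then have $db_{v_j}(\xi)=c\,b_{v_j}(x)^2$. The
left sides sum to zero, so $c=0$ and $\xi=0$, a contradiction.
\end{proof}

We need the following special case of \cite[Thm~2.2]{EM}.

\medskip
\noindent{\it Let $n\ge3$, let $\Omega\subset\cx^n$ be the connected complement of a compact set, and let
$o\in\Omega$. Let $h:\rl\times S^{n-1}\to\Omega\setminus\{o\}$ be a proper embedding with bounded image that is
Lagrangian outside a compact set and, near $-\infty$, is the cone with vertex $o$ over a loose Legendrian
sphere. Suppose that $dh$ is homotopic, with compact support and through injective bundle maps, to a
Lagrangian bundle map. Then $h$ is isotopic with compact support to a Lagrangian embedding.}
\medskip

The cohomological hypothesis in \cite{EM} holds here because $\om$ is exact and the ends are simply connected.
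The hypothesis of infinite Gromov width for $n=3$ holds because the image is bounded.

\begin{lemma}\label{l.fill}
Let $n\ge3$, and let $\Omega$ be an $(n-1)$-connected complement of a compact set in $\cx^n$. Let $h$ be a
proper Lagrangian embedding of $\{x\in\rl^n:|x|\ge1\}$ into $\Omega$ with bounded image. Then $h$ agrees
outside a compact set with a smooth injective map $\rl^n\to\Omega$ that is a Lagrangian embedding off the
origin and has a conical point at the origin.
\end{lemma}

\begin{proof}
Since $\pi_{n-1}(\Omega)=0$, the map $h$ extends to $\rl^n$. Since $\Omega$ is simply connected and $n\ge3$, we
can make it an embedding, without changing it near infinity, by adding kinks and using the Whitney trick. We
may assume that it is affine near $0$. Put $o=h(0)$, and identify $\rl^n\setminus\{0\}$ with
$\rl_s\times S^{n-1}$. This cylinder deformation retracts into a neighbourhood of the end $+\infty$. So there is
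a homotopy $\Psi_t$ of injective bundle maps from $dh$ to a Lagrangian one, stationary near $+\infty$.

Evaluation at $\partial_s$ is a fibration over $\cx^n\setminus\{0\}$, both on injective linear maps and on
Lagrangian ones. Hence we can deform $\Psi_t$ near $-\infty$ so that $\Psi_t(\partial_s)$ is the radial field
for all $t$. The rest of $\Psi_t$ is then a formal Legendrian structure on the link of $h$ at $o$. Because
$n\ge3$, this formal Legendrian embedding is formally isotopic to a loose Legendrian embedding, see
\cite[Ch.~7]{CE} and \cite[Prop.~2.1]{EM}. Insert the trace of the formal isotopy in a small spherical shell
about $o$, and continue by the cone over the loose sphere $\Lambda$. The theorem above now gives a Lagrangian
embedding. Near $o$ we parametrize it by $x\mapsto o+e^{-1/|x|}\Lambda(x/|x|)$, which is smooth at $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.high}]
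{\it Step 1: the polyhedral part.} As $K$ is a barycentric subdivision, its vertices can be coloured by
$0,\dots,n$ so that each top simplex has one vertex of each colour. Let $\Delta\subset\rl^n$ be a simplex with
vertices $a_0,\dots,a_n$ and barycentric coordinates $u_0,\dots,u_n$. The only linear relation among the
constant vectors $\nabla u_j$ is $\sum\nabla u_j=0$. Choose distinct real numbers $c_v$, and let $\ell$ be the
map that is affine on simplices and has
$$
\ell(v)=a_j+i\,c_v\nabla u_j\qquad\text{for $v$ of colour $j$}.
$$
It sends the top simplex $[v_0,\dots,v_n]$, with $v_j$ of colour $j$, onto the graph over $\Delta$ of the
gradient of $\frac12\sum c_{v_j}u_j^2$. This graph is Lagrangian.

The graphs for $[v_0,\dots,v_n]$ and $[w_0,\dots,w_n]$ meet over a point of $\Delta$ exactly when
$(c_{v_j}-c_{w_j})u_j$ is a number $\mu$ independent of $j$. If $\mu=0$, then $v_j=w_j$ whenever $u_j>0$, so the
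two preimages are the same point of $K$. If $\mu\ne0$, then all $u_j$ are positive and the point is determined
by the two simplices. Thus $\ell$ fails to be injective only at finitely many points, all inside open top
simplices. The map $f=\ell\circ\beta$ is smooth by Lemma~\ref{l.beta}. Choose a smooth closed ball $B_i$ in each
open top simplex so that all these points lie in the interiors of the balls.

\smallskip
\noindent{\it Step 2: the top cells.} We redefine $f$ inside the balls one at a time. Suppose that $f$ is smooth
and injective on $M_i=M\setminus\bigcup_{j\ge i}\inte B_j$, and put $\Omega=\cx^n\setminus f(M_i)$. By general
position $\Omega$ is simply connected. The manifold $M_i$ is connected with nonempty boundary, so its
cohomology vanishes in degrees $\ge n$. By Alexander duality and the Hurewicz theorem, $\Omega$ is
$(n-1)$-connected. On a thin collar in $\inte B_i\cong\rl^n$ the map $\ell\circ\beta$ is a proper Lagrangian
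embedding into $\Omega$. Lemma~\ref{l.fill} extends it over $B_i$, and makes $f$ smooth and injective on
$M_{i+1}$. After the last ball, $f(M)$ is a singular Lagrangian set.
\end{proof}

\section{Rational convexity of singular Lagrangian sets}

\begin{prop}\label{p.approx}
If $X\subset\cx^n$ is a singular Lagrangian set, then $R(X)=C^0(X)$. In particular, $X$ is rationally convex.
\end{prop}

For smooth Lagrangian submanifolds this follows from \cite{DS}. We construct the denominators as sums of
Gaussian peak functions with matching phases, as Auroux, Gayet and Mohsen \cite{AGM} do for smooth isotropic
submanifolds. At the singularities the phases need not match, and we compensate by giving larger weights to
smaller strata.

\begin{proof}
Put $X_{-1}=\emptyset$ and $X_n=X$. For $0\le j<n$ let $X_j$ be the union of $\ell(K^j)$ and the conical
points. Write $d_j(\zeta)=\min\{1,\dist(\zeta,X_{j-1})\}$ and $\langle z,\zeta\rangle=\sum z_k\bar\zeta_k$.

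\smallskip
\noindent{\it Step 1: the phase.} We claim that there are a function $g:X\to\rl$, not necessarily continuous,
and a finite set $E\subset\rl$ such that
$$
\psi(z,\zeta)=\operatorname{Im}\langle z,\zeta\rangle-2g(z)+2g(\zeta)
$$
has the following property. For every $\e>0$ there is $\delta>0$ such that
\begin{equation}\label{e.phase}
\dist(\psi(z,\zeta),E)\le\e|z-\zeta|^2\qquad\text{if }\zeta\in X_j,\ z\in X,\ |z-\zeta|\le\delta\,d_j(\zeta).
\end{equation}

The form $\lst$ has local primitives on $X$. Indeed, near a singular point $X$ is an isotropic cone in some
Darboux chart, and the radial form of that chart vanishes on $X$ and differs from $\lst$ by an exact form.
Cover $X$ by finitely many open sets with primitives defined near their closures. The differences of these
primitives are locally constant, so they take finitely many values on the overlaps. Let $g(z)$ be the value at
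$z$ of any one of them. The integral of $\lst$ over the segment from $\zeta$ to $z$ is
$\frac12\operatorname{Im}\langle z,\zeta\rangle$. Hence, if $\gamma\subset X$ is a short path from $\zeta$ to
$z$, then $\psi(z,\zeta)$ equals twice the symplectic area between $\gamma$ and the segment, plus an element of
a fixed finite set $E$.

It remains to choose $\gamma$. Near $\ell(K^{n-1})$, for small $\delta$ the ball of radius $\delta d_j(\zeta)$
about $\zeta$ meets only simplices that contain $\zeta$. So the segment itself lies in $X$, and the area is
zero. If $\zeta$ is a conical point, we take the image of a ray under the Darboux chart. If $\zeta$ is away
from the singularities, we take a geodesic of $X$. In both cases the area is $O(|z-\zeta|^3)$. If $\zeta$ is at
a small distance $d>0$ from a conical point, we take the image of a geodesic of the cone. By homogeneity its
curvature is $O(1/d)$, so the area is $O(|z-\zeta|^3/d)=O(\delta|z-\zeta|^2)$. This proves \eqref{e.phase}.

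\smallskip
\noindent{\it Step 2: the weights.} There is a function $\tau(r)$, tending to $0$ as $r\to\infty$, such that
$\sum_{a\in A,\,|a|\ge r}e^{-|a|^2/2}\le\tau(r)$ for every $1$-separated set $A\subset\cx^n$. Put $w_n=1$. Given
$w_j$, choose $r_j\ge1$ with $w_j\tau(r_j)\le1/(16(n+1))$, let $\delta_j$ correspond to $\e=1/(2r_j^2)$ in
\eqref{e.phase}, and set
$$
\rho_j=r_j+r_j/\delta_j+1,\qquad w_{j-1}=8\,w_j\,\tau(0)\,e^{\rho_j^2/2}.
$$

\smallskip
\noindent{\it Step 3: the denominator.} By Dirichlet's theorem there are arbitrarily large integers $N$ with
$\dist(Ne,2\pi\mathbb Z)<1/2$ for all $e\in E$. For such $N$ let $A_j$ be a maximal $N^{-1/2}$-separated subset
of $X_j$. For $F\in C^0(X)$ define the entire function
$$
G_N[F](z)=\sum_{j=0}^nw_j\sum_{\zeta\in A_j}F(\zeta)\,
\exp\Bigl(N\bigl(\langle z,\zeta\rangle-\tfrac12|\zeta|^2+2ig(\zeta)\bigr)\Bigr).
$$
Fix $z\in X$. After division by $\exp\bigl(N(\frac12|z|^2+2ig(z))\bigr)$, the exponential becomes
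$$
k(z,\zeta)=\exp\bigl(-\tfrac N2|z-\zeta|^2+iN\psi(z,\zeta)\bigr).
$$
Let $s_j=\sum_{\zeta\in A_j}|k(z,\zeta)|$ and $s=\sum w_js_j$. By maximality of $A_n$ we have
$s\ge e^{-1/2}>1/2$. We divide the terms $w_jk(z,\zeta)$, $\zeta\in A_j$, into three groups.

The terms with $\sqrt N|z-\zeta|>r_j$ have total modulus at most $1/16\le s/8$.

Next consider the terms with $\delta_jd_j(\zeta)<|z-\zeta|\le r_j/\sqrt N$. If there is one for a given $j$ and
$N$ is large, then $d_j(\zeta)<1$, so $j\ge1$ and some point of $A_{j-1}$ lies within $\rho_j/\sqrt N$ of $z$.
Then $s_{j-1}\ge e^{-\rho_j^2/2}$, and these terms have total modulus at most
$w_j\tau(0)\le w_{j-1}s_{j-1}/8$. Summed over $j$, this is at most $s/8$.

For the remaining terms, \eqref{e.phase} shows that $N\psi$ is within $1$ of $2\pi\mathbb Z$. Hence
$\operatorname{Re}k\ge|k|/2$ for them. Altogether,
$$
\operatorname{Re}\sum_jw_j\sum_{\zeta\in A_j}k(z,\zeta)\ \ge\ \frac12\cdot\frac{3s}4-\frac s4\ >\ \frac1{16}.
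$$
Thus $G_N[1]$ has no zeros on $X$, and
$$
\Bigl|\frac{G_N[F](z)}{G_N[1](z)}-F(z)\Bigr|\le16\sum_jw_j\sum_{\zeta\in A_j}|F(\zeta)-F(z)|\,e^{-N|z-\zeta|^2/2}.
$$
The weights do not depend on $N$, and $F$ is uniformly continuous, so the right side tends to zero uniformly on
$X$. Replacing the two entire functions by Taylor polynomials gives $F\in R(X)$.
\end{proof}

\section{Rational approximation on manifolds}

It remains to pass to the limit in dimension two. Let $S$ be a closed connected surface with a Riemannian
metric. We call a smooth map $f:S\to\cx^2$ an {\it approximant} if there is a finite family $\mathcal D$ of
disjoint closed discs in $S$ with the following properties.
\begin{itemize}
\item[(a)] The map $f$ is constant on each $D\in\mathcal D$. Outside the discs it is a Lagrangian embedding
that omits these constant values.
\item[(b)] Each such value $o$ is the centre of a Darboux chart in which, near every $D$ with $f(D)=o$,
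$$
f=\rho_D(r)\,\Lambda_D(\theta).
$$
Here $(r,\theta)$ are polar coordinates with $D=\{r\le1\}$, the function $\rho_D$ vanishes for $r\le1$ and has
$\rho_D'>0$ for $r>1$, and the knots $\Lambda_D$ with $f(D)=o$ form an admissible link.
\end{itemize}
The image of an approximant is a singular Lagrangian set. By Proposition~\ref{p.surf}(i) approximants exist, and
we can choose the discs as small as we like.

\begin{lemma}\label{l.iter}
Let $(f,\mathcal D)$ be an approximant and $\eta>0$. Arbitrarily $C^\infty$-close to $f$ there is an
approximant $(f',\mathcal D')$ such that the discs of $\mathcal D'$ have diameter less than $\eta$, and every
fibre of $f'$ is a point or lies in one disc of $\mathcal D$.
\end{lemma}

\begin{proof}
For each value $o$, Proposition~\ref{p.surf}(ii) gives disjoint pinched planes $Y_D$ that agree at infinity with
the cones over the $\Lambda_D$, $f(D)=o$. Choose a smooth map $\phi_D$ from a neighbourhood of $D$ to $\cx^2$ as
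follows. On $\{r\le1+\delta\}$ it parametrizes, in the manner of (a) and (b), a large compact part of $Y_D$,
sending finitely many discs of diameter less than $\eta$ inside $D$ to the conical point. For $r\ge1-\delta$ it
equals $\mu(r)\Lambda_D(\theta)$, where $\mu\ge0$, $\mu'>0$ on $[1-\delta,1+\delta]$, and $\mu=0$ for
$r\ge1+2\delta$.

In the chart at $o$ put $f'=f+\e\phi_D$ near $D$, and put $f'=f$ elsewhere. For small $\e>0$ the function
$\rho_D+\e\mu$ has positive derivative for $r\ge1-\delta$. So $f'$ replaces the cone over $\Lambda_D$ by
$\e Y_D$. Dilations preserve Lagrangian surfaces, conical points and their links, so $f'$ is an approximant.
The $Y_D$ are disjoint, which gives the statement on fibres, and $f'\to f$ in $C^\infty$ as $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
(i) First let $M$ be closed and connected. For $n=1$ take $f_1=e^{i\theta}$. For $n\ge3$ combine
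Propositions~\ref{p.high} and~\ref{p.approx}.

Let $n=2$. Fix real $1$-Lipschitz functions $F_1,\dots,F_q$ that separate the points of $M$. Suppose that $f^k$
is an approximant whose fibres have diameter less than $1/k$. By a partition of unity on $f^k(M)$, each $F_j$
is within $1/k$ of a continuous function of $f^k$. By Proposition~\ref{p.approx} there are rational functions
$R_{jk}$, with denominators free of zeros on $f^k(M)$, such that
\begin{equation}\label{e.open}
\max_M|R_{jk}\circ f^k-F_j|<2/k,\qquad j=1,\dots,q.
\end{equation}
These conditions persist when $f^k$ is replaced by any map within some $\e_k>0$ of it in $C^0$.

By Lemma~\ref{l.iter} we can construct inductively approximants $f^k$, $k\ge1$, with fibres of diameter less
than $1/k$, discs of diameter less than $1/(k+1)$, and
$$
\|f^{k+1}-f^k\|_{C^k}<2^{-k}\min\{1,\e_1,\dots,\e_k\}.
$$
They converge in $C^\infty$ to a map $f$, and \eqref{e.open} holds for every $k$ with $f$ in place of $f^k$. The
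closure of the rational combinations of $f$ is therefore an algebra containing the constants and
$F_1,\dots,F_q$. By the Stone--Weierstrass theorem it is $C^0(M)$.

If $M$ is connected with boundary, restrict the functions from its double. If $M$ is disconnected, translate
the images of its components so that their first coordinates lie in disjoint closed discs. By Runge's theorem,
the characteristic function of each image is a uniform limit, on the union of the images, of polynomials $\chi$
in $z_1$. If $Q$ has no zeros on that image, then $\chi P/(\chi Q+1-\chi)$ approximates $P/Q$ there and $0$ on
the other images, with no poles on any of them. In all cases $f$ separates points, and $R(f(M))=C^0(f(M))$.

\smallskip
(ii) We use the argument of Rossi and Basener, see \cite[Thm~1.2.11]{St} and \cite{GS1}. Let $q_1,q_2,\dots$
list the polynomials with coefficients in $\mathbb Q+i\mathbb Q$ and no zeros on $X=f(M)$, each infinitely many
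times, and let $Q_k=q_1\cdots q_k$. Choose $c_k>0$ decreasing so fast that
$f_{n+1}=\sum_kc_k/(Q_k\circ f)$ converges in $C^\infty(M)$ and
$|Q_{k-1}\sum_{j>k}c_j/Q_j|<c_k/k$ on $X$. Then $c_k^{-1}(Q_{k-1}\circ f)f_{n+1}$ differs from $1/(q_k\circ f)$
by a polynomial in $f$ and an error less than $1/k$. So the closed algebra generated by $f_1,\dots,f_{n+1}$
contains all $1/(q_k\circ f)$, and by (i) it is $C^0(M)$.

\smallskip
Finally, let $M$ be closed. Fewer functions in (i) would embed $M$ topologically as a rationally convex subset
of $\cx^{n-1}$, and fewer functions in (ii) would embed it as a polynomially convex subset of $\cx^n$. Both are
impossible by \cite[Cor.~2.3.5 and 2.3.10]{St}.
\end{proof}

\end{document}
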